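# Collisions of tangent spaces and the generic rank of tensors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for $k\ge3$ all secant varieties of $(\mathbb P^{a-1})^k$ have the expected dimension, except for $(\mathbb P^2)^3$ and $(\mathbb P^1)^4$. This answers a question of Abo, Ottaviani and Peterson and determines the generic rank of $a\times\dots\times a$ tensors of every order. We also prove their conjecture on arbitrary Segre varieties whenever the largest dimension is below the conjectured threshold by a factor $O(k)$.

## 1. Results

We work over $\mathbb C$. Let $k\ge3$ and $2\le a_1\le\dots\le a_k$. Let $X$ be the Segre variety $\mathbb P^{a_1-1}\times\dots\times\mathbb P^{a_k-1}$, and put
$$N=a_1\cdots a_k,\qquad m=1+\sum(a_i-1).$$
By Terracini's lemma, the cone over the $s$-th secant variety has the same dimension $d_s$ as the span of $s$ general affine tangent spaces. We call $X$ *non-defective* if $d_s=\min(sm,N)$ for all $s$. A general tensor then has rank $\lceil N/m\rceil$.

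Abo, Ottaviani and Peterson [AOP] asked whether $(\mathbb P^2)^3$ and $(\mathbb P^1)^4$ are the only defective cases with equal factors. More generally, they proposed that $X$ is non-defective whenever
$$a_k\le a_1\cdots a_{k-1}-\sum_{i<k}(a_i-1)+1,\tag{1}$$
except for the formats $(3,4,4)$, $(3,2u+1,2u+1)$ and $(2,2,u,u)$. If (1) fails, $X$ is known to be defective.

**Previous results.**

- Strassen [S] and Lickteig [L] settled three-factor formats under arithmetic conditions. Lickteig proved that $(\mathbb P^{a-1})^3$ is non-defective exactly when $a\ne3$.
- Catalisano, Geramita and Gimigliano [CGG] proved that $(\mathbb P^1)^k$ is non-defective exactly when $k\ne4$.
- [AOP] settles $s\le6$. For $(\mathbb P^{a-1})^k$ it leaves a window of $a-1$ values of $s$ near $N/m$.
- Gesmundo [G] proved, with computer assistance, that $(\mathbb P^{a-1})^4$ is non-defective for $3\le a\le8$ and $a=10$. He left $a=9$ and $a=11$ open.
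- Chiantini, Ottaviani and Vannieuwenhoven [COV] settled $s<N/m$ for $N\le15000$ by computer.
- Taveira Blomenhofer and Casarotti [BC] proved $d_s=\min(sm,N)$ for every format when $|s-N/m|\ge m$.

The values of $s$ nearest to $N/m$ are the hardest, and they decide the generic rank. The following theorems cover all $s$.

**Theorem A.** *For $k\ge3$ and $a\ge2$, the variety $(\mathbb P^{a-1})^k$ is non-defective unless $(k,a)=(3,3)$ or $(4,2)$. Outside these two cases the generic rank in $(\mathbb C^a)^{\otimes k}$ is*
$$\left\lceil \frac{a^k}{k(a-1)+1}\right\rceil .$$

**Theorem B.** *There is an absolute constant $K$ such that $X$ is non-defective whenever*
$$a_k\le \frac{a_1\cdots a_{k-1}}{Kk}.$$

Theorem B is new already for $k=3$. We do not compute $K$, and we do not settle the range between this bound and (1). The proofs use the results of [L], [CGG] and [G] stated above and need no further computer calculation.

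**Method.** Massarenti and Rischter [MR] let points collide, compare the limit of the span of their tangent spaces with a coordinate subspace, and apply semicontinuity. Their limit lies inside an osculating space, which wastes dimensions. We collide points in only one factor, so that the limit *contains* a coordinate subspace and nothing is wasted.

These collisions move prescribed numbers of conditions between slices of the tensor space. That removes the divisibility obstruction in the splitting method of [S, L, AOP], much as the differential Horace method [AH] does for Veronese varieties. Collisions of a different kind are used in [GO].

## 2. Transfers

Let $A_i=\mathbb C^{a_i}$, and let $X_i$ be the Segre variety of the first $i$ factors, spanning $V_i$. Put
$$N_i=\dim V_i,\qquad n_i=\dim X_i,\qquad q_i=\lceil N_i/m\rceil,$$
so that $q_i=\lceil q_{i+1}/a_{i+1}\rceil$. Write $B,C,A$ for $A_{k-2},A_{k-1},A_k$, of dimensions $b\le c\le a$. Put
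$$M=N_{k-1},\quad n=n_{k-1},\quad q=q_{k-1},\qquad M'=N_{k-2},\quad n'=n_{k-2},\quad j=q_{k-2},$$
and $\theta=M/m$. Thus $m=n+a$. Points of $Y=X_{k-1}$ are written $y=z\otimes\beta\otimes\gamma$, with $z$ omitted if $k=3$. All spans are vector spaces, so a point has dimension 1 and a line has dimension 2.

We use four elementary facts.

**(F1)** The dimension of a span can only drop under specialization. Finitely many independence conditions on an irreducible parameter space may be checked at different specializations.

**(F2)** Adding a general point of a nondegenerate irreducible variety to a proper subspace raises its dimension by one.

**(F3)** For $u\le p\le p'$, the span of $u$ general tangent spaces of $\mathbb P^{p-1}\times\mathbb P^{p'-1}$ has dimension $u(p+p'-1)-u(u-1)$. The quotient is the space of $(p-u)\times(p'-u)$ matrices.

**(F4)** The span of the tangent spaces at $e\otimes\beta\otimes\gamma$ and $e'\otimes\beta'\otimes\gamma'$ contains $(e-e')\otimes\beta\otimes\gamma'$. If $e,e'$ collide with limiting direction $v$, the limit of the span therefore contains $v\otimes\beta\otimes\gamma'$.

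It suffices to treat $s\in\{\lfloor N/m\rfloor,\lceil N/m\rceil\}$. Fix a basis $e_\alpha$ of $A$, and call the indices $\alpha\in\mathbb Z/a$ *slots*. Distribute the $s$ points so that slot $\alpha$ receives $s_\alpha\in\{q-1,q\}$ of them. Call the slot *heavy* if $s_\alpha=q$ and *light* otherwise.

A *transfer of size $r$*, where $2\le r\le c$, is a set $I$ of $r$ slots. Each is labelled *source*, *target* or *idle*, with equally many sources and targets. The transfer uses two points from each source and one from each idle slot, hence $r$ points in all.

A *plan* is a family of transfers using disjoint sets of points. Unused points are *ordinary*. The *load* of a slot is
$$L_\alpha=s+s_\alpha n+\sum_{I:\ \alpha\text{ target}}|I|-\sum_{I:\ \alpha\text{ source}}|I|.$$
The loads sum to $sm$. The plan is *balanced* if all loads are at most $M$, or all are at least $M$. In that case
$$\sum_\alpha\min(L_\alpha,M)=\min(sm,N).\tag{2}$$

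For ordinary points take $y_i\in Y$ general. For each transfer, independently, take a general $z$ and general subspaces $B_2\subset B$ and $C_r\subset C$ of dimensions $2$ and $r$. Its points are general points $y_i=z\otimes\beta_i\otimes\gamma_i$ of the box $Q_I=z\otimes B_2\otimes C_r$.

**Lemma 1.** *For each transfer let $A_I\subset A$ have dimension $|I|$. Choose nonzero $v_1,\dots,v_s\in A$, with $v_i\in A_I$ for the points of that transfer. Then*
$$\dim\Big(\sum_iT_{v_i\otimes y_i}X+\sum_IA_I\otimes Q_I\Big)\le d_s.$$

*Proof.* By (F1) we may assume that the $v_i$ of each transfer form a basis of $A_I$. The tangent spaces contain $v_i\otimes z\otimes B_2\otimes\gamma_i$. For $l\ne i$ they contain both $v_i\otimes z\otimes\beta_i\otimes\gamma_l$ and $v_i\otimes z\otimes\beta_l\otimes\gamma_l$, and $\beta_i,\beta_l$ span $B_2$. So their sum already contains $A_I\otimes Q_I$. ∎

Now let all the $v_i$ of slot $\alpha$ collide at $e_\alpha$, and take $A_I=\langle e_\alpha:\alpha\in I\rangle$. Lemma 1 gives $d_s\ge\sum\dim U_\alpha$, where
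$$U_\alpha=\langle y_1,\dots,y_s\rangle+\sum_{i\text{ in slot }\alpha}T_{y_i}Y+\sum_{I\ni\alpha}Q_I.$$
Let $U_\alpha^\circ$ be the same span with the ordinary points of the other slots omitted, and let $f_\alpha$ be the number omitted. By (F2) and (2), a balanced plan proves $d_s=\min(sm,N)$ provided that
$$\dim U_\alpha^\circ\ge L_\alpha-f_\alpha\quad\text{for all }\alpha.\tag{3}$$

## 3. A criterion for four or more factors

Let $k\ge4$. Since $m\ge a_1+3a_2-3$, we have $q_2\le\lceil a_1/3\rceil\le a_1/2$. Consider the condition
$$q_in_i+q_{i+1}\le N_i\qquad(2\le i\le k-2).\tag{H}$$
Using $\lceil x\rceil<x+1$ and integrality, its $i$-th inequality follows from
$$N_i(m-n_i-a_{i+1})\ge mn_i.\tag{4}$$

We also use a *greedy rule*. Suppose the free capacities, or *rooms*, of some bins differ by at most $\sigma\ge2$. Subtract the same amount, 1 or 2, from each of the $r$ largest rooms. Then the rooms still differ by at most $\sigma$.

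**Lemma 2.** *Assume (H), and let $3\le i\le k-2$. Take $u\le q_i$ general tangent spaces of $X_i$ and $\lambda$ general lines $x\otimes F$, where $x\in X_{i-1}$ and $F\subset A_i$ has dimension 2. They are independent if $\lambda=0$ or*
$$u(n_i+1)+2\lambda+n_{i-1}\le N_i.$$

*Proof.* Specialize the last coordinates of the $u$ points evenly to basis vectors of $A_i$. The $l$-th layer, a copy of $V_{i-1}$, receives $u_l\le q_{i-1}$ tangent spaces and $u-u_l$ general points. Their dimensions add up to $u+u_ln_{i-1}$, which is at most $N_{i-1}$ by (H). For $i>3$ they are independent, by induction and (F2).

For $i=3$, let the points of layer $l$ arrive with distinct speeds from the direction of basis vector $l+1$, with indices read cyclically. By (F4), layer $l+1$ receives the whole $u_l\times u_l$ block spanned by their first two coordinates. The diagonal of this block was already counted among the points. Since $u_l+u_{l+1}\le a_1$, the block injects into the quotient in (F3). Layer $l$ therefore has
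$$u+\big[u_ln_2-u_l(u_l-1)\big]+u_{l-1}(u_{l-1}-1)\tag{5}$$
generators. The total is unchanged. Both $xn_2-x(x-1)$ and $x(x-1)$ are nondecreasing on the integers $0\le x\le q_2$. So (5) lies between $u+\lfloor u/a_3\rfloor n_2$ and $u+\lceil u/a_3\rceil n_2$, and the generators are independent by (H) and (F2).

In both cases the rooms left in the layers are nonnegative and differ by at most $n_{i-1}$. Specialize each $F$ in turn to the coordinate plane of the two roomiest layers. This adds a general point to each. It is possible whenever the total room exceeds $n_{i-1}$, which the hypothesis guarantees. ∎

For a plan, let $S$ be the sum of the sizes of its transfers, and put
$$E=S+\max_\alpha\sum_{I:\ \alpha\text{ target}}|I|\le2S.$$

**Proposition 3.** *Assume (H). Suppose a balanced plan has all sizes at most $r$, where $r\ge2$, and each slot lies in at most $\lambda$ transfers. Suppose that*
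$$M-q(n+1)\ge E+c+(r-1)n'\tag{P}$$
*and*
$$\begin{cases}j(n'+1)+2\lambda+n_{k-3}\le M'&\text{if }k\ge5,\\[2pt] c\ge4,\ \ 2j<b,\ \ \lambda\le(a_1-2j)\lfloor\frac{b-j}2\rfloor+j\lfloor\frac{b-2j-1}2\rfloor&\text{if }k=4.\end{cases}\tag{Q}$$
*Then $d_s=\min(sm,N)$.*

*Proof.* We prove (3) for a fixed slot $\alpha$. Call the points of this slot *own points*.

*Splitting into columns.* Specialize the $\gamma_i$ to basis vectors of $C$, called *columns*. List the own points with each source pair consecutive, and deal them cyclically to the columns. Column $l$ gets $u_l\le j$ of them. The points of each transfer $I$ will occupy a set $J$ of $|I|$ distinct columns.

The span now splits into subspaces of $V_{k-2}$, one for each column. An ordinary own point contributes a tangent space of $X_{k-2}$ to its column and a point to every other column. A transfer contributes a tangent space to the column of each own point that it uses. Its contributions to the remaining columns are as follows, where "line" means $z\otimes B_2$.

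| Role of $\alpha$ | Columns in $J$ | Columns outside $J$ | Total dimension, with tangent spaces |
|---|---|---|---|
| source | line | line | $2n$ |
| idle | line | point | $n+\lvert I\rvert$ |
| target | line | nothing | $2\lvert I\rvert$ |
| not in $I$ | point | nothing | $\lvert I\rvert$ |

All these dimensions add up to $L_\alpha-f_\alpha$. The objects in any one column come from different transfers or ordinary points, so they are general.

If $k=4$, we also perform the collision of Lemma 2, sending the block of column $l$ to column $l+2$. A source pair occupies adjacent columns, so no transfer has own points in both $l$ and $l+2$.

*Choosing the sets $J$.* The count in column $l$ is at most a base count plus a surcharge. The base count is $s_\alpha+u_ln'$, modified as in (5) if $k=4$. Each transfer with $l\in J$ adds a surcharge of $0,1,2,1$ in the four roles of the table.

After the base counts, the rooms are nonnegative by (H). They differ by at most $n'$ and total at least $M-q(n+1)$.

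If $\alpha$ is a source, complete $J$ arbitrarily. Charge every other transfer in turn to the $|I|$ roomiest columns. If $\alpha$ is idle, take for $J$ the column of the own point and $|I|-1$ other columns among those charged.

A step can fail only if fewer than $r$ columns have room at least 2. By the greedy rule the total room would then be at most $c+(r-1)n'$. This contradicts (P), because less than $E$ has been charged so far. So every column has count at most $M'$.

*Independence in a column.* By (F2) we may ignore the general points. For $k\ge5$, apply Lemma 2 and (Q).

For $k=4$, pass to the quotient in (F3). It has at least $a_1-j$ rows, each of length at least $b-j$. Place the incoming block in at most $j$ coordinate rows. If a transfer has an own point in column $l-2$, its line adds one general vector to the row of that point. So each block row holds at most $j+1$ general vectors. Every other line is general, and can be specialized to two general vectors in any row. By (Q) they all fit. ∎

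## 4. Proof of Theorem A

Let all $a_i=a$. By [L], [CGG] and [G], we may assume that $k\ge4$ and $a\ge3$, and that $a\ge9$ if $k=4$.

**Condition (H).** Inequality (4) reads $a^i(k-i-1)\ge im$, and it persists when $k$ increases.

- For $k=i+2$ it holds if $i=2$ and $a\ge8$, if $i=3$ and $a\ge4$, and if $i\ge4$.
- For $k=i+3$ it holds if $i=2$ and $a\ge4$, and if $i=a=3$.

Two cases remain, both with $a=3$. For $i=2$ we have $q_2n_2+q_3\le7\le9$. For $(k,i)=(5,3)$ we have $q_3n_3+q_4=26\le27$.

**A plan.** Suppose there are $g$ heavy and $h$ light slots. The empty plan gives them loads $M+\kappa$ and $M-(n-\kappa)$, where $\kappa=s+qn-M$. If it is balanced, we use it. Otherwise $g,h>0$ and $0<\kappa<n$. We can then balance the loads by moving
$$T=\min\big(g\kappa,\,h(n-\kappa)\big)\le\sqrt{gh\kappa(n-\kappa)}\le an/4$$
units from heavy to light slots, changing each load by at most $n-1$.

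Pair up the slots whose required change is odd. Give each pair one transfer of size 3, in either direction, with distinct idle slots for distinct pairs. The remaining changes are even and at most $n+2$ in absolute value. Their positive parts total at most $T+3a/2$. Realize them directly by transfers of size 2. Then
$$r=3,\qquad\lambda\le n/2+3,\qquad E\le an/4+3a+n+2.$$
This uses at most $n+3$ points of a heavy slot and at most 5 of a light slot.

Using $q<\theta+1$ and $j<\theta/a+1$, we see that there are enough points, that (P) holds, and that (Q) holds for $k\ge5$, provided respectively that
$$\theta>n+2,\qquad(a-1)\theta\ge\frac{an}4+2a+4n+5,\qquad2(a-1)\theta\ge a(3n'+7).\tag{6}$$
Here $n=(k-1)(a-1)$ and $\theta=a^{k-1}/(n+a)$.

The first two inequalities hold at $(k,a)=(4,11)$, and all three hold at $(5,5)$. All three also hold at $(5,6)$, $(6,4)$ and $(7,3)$, even with $3n'+7$ replaced by its upper bound $3n+1$. After this replacement they are lower bounds for $\theta/n$ that decrease with $a$ and $k$, while $\theta/n$ increases. So they persist.

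For $k=4$ and $a\ge11$ we still need (Q). Here $j=\lfloor a/4\rfloor+1$ and $\lambda\le(3a+3)/2$. The bound in (Q) equals $26,20,28,38,47$ for $a=11,\dots,15$. For $a\ge16$ it is at least $(a/2-2)(3a/4-2)/2$. In every case this suffices.

**The remaining cases.** These are $(k,a)=(4,9),(4,10),(5,4),(6,3),(5,3)$. For
$$(k,a,s)=(4,9,198),\ (4,10,270),\ (4,10,271),\ (5,4,64),\ (6,3,57),$$
the empty plan is balanced and Proposition 3 applies. It also applies to the following two plans.

- For $(4,9,199)$ we have $g=1$, $\kappa=22$, $n=24$. Send a transfer of size 2 from the heavy slot to each light slot. Then (P) reads $154\ge43$ and (Q) reads $8\le12$.
- For $(6,3,56)$ we have $g=2$, $\kappa=3$, $n=10$. Send a transfer of size 3 from each heavy slot to the light slot. Then (P) reads $34\ge31$ and (Q) reads $73\le81$.

For $(k,a)=(5,3)$ we choose the columns in the proof of Proposition 3 by hand. Here $M=81$. A heavy slot has $(u_l)=(3,3,2)$ and rooms $(1,1,7)$. A light slot has $(u_l)=(3,2,2)$ and rooms $(2,8,8)$. Lemma 2 allows one line with three tangent spaces, and two lines with two tangent spaces.

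- For $s=23$ the initial loads are $(87,87,79)$. One transfer of size 2 into the light slot balances them, and any choice of columns works.
- For $s=22$ the initial loads are $(86,78,78)$. Transfers of sizes 3 and 2 from the first slot to the second and third give $(81,81,80)$. In the heavy slot, put both source pairs in the first two columns. In each light slot, put the transfer of size 2 in the last two columns.

This proves Theorem A. ∎

## 5. Plans that use few points

From now on assume $M\ge Kka$ with $K$ large. By [CGG] we may assume $a\ge3$. Constants in $O(\cdot)$ are absolute. Limits and $o(\cdot)$ refer to $K\to\infty$, uniformly in the format.

Since $M'\ge\max(Kk,2^{k-2})$, we have $M'/k^2\to\infty$. Since $M/a\ge Kk$ and $M/n\ge M'/k$, we have $\theta/k\to\infty$. Also $m\to\infty$ and $m\le ka$. Hence
$$R:=M-q(n+1)\ge\theta(a-1)-n-1\ge\frac{\theta a}2\ge\frac M{2k},\qquad ka=o(R).\tag{7}$$

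A *flow* is a loopless directed multigraph on the slots with nonnegative integer edge weights. An edge of weight $\tau$ moves $\tau$ units of load from its tail to its head. Call a flow *sparse* if its degrees are $O(1)$ and its **distinct** weights have sum $O(n)$.

**Lemma 4.** *A sparse flow balances the loads of the empty plan.*

*Proof.* Define $g,h,\kappa$ as in Section 4. We may assume $g,h>0$ and $0<\kappa<n$. For $v=(v_1,v_2)$ put $|v|=v_1+v_2$ and $\phi(v)=v_1\kappa-v_2(n-\kappa)$.

If $\phi(g,h)\le0$, set aside as many light slots as possible while keeping this inequality. Otherwise set aside as many heavy slots as possible while keeping $\phi\ge0$. The vector $P$ counting the remaining heavy and light slots satisfies $|\phi(P)|\le n$. It suffices to move the signed excesses of all these slots into one of them.

Take a rooted binary tree with these slots as leaves. The *type* $v$ of a node counts the heavy and light leaves below it. Assign the internal nodes to distinct slots among the leaves. Send $\phi(v)$ units from each node to its parent, reversing negative edges and discarding loops. This has the required effect, with degrees at most 4. We have
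$$|P|\,\phi(v)=|v|\,\phi(P)+n\det(v,P).$$
So it suffices to find a tree whose distinct types satisfy $\sum\big(|v|+|\det(v,P)|\big)=O(|P|)$.

Write $P=g_1P_0+g_0P_1$, where $P_0,P_1$ are the unit vectors and $g_0\ge g_1$. Run Euclid's algorithm $g_{i-1}=u_ig_i+g_{i+1}$, and put $P_{i+1}=P_{i-1}+u_iP_i$. Then
$$P=g_iP_{i-1}+g_{i-1}P_i,\qquad|\det(P_i,P)|=g_i.$$
At the end $P$ is a multiple of the last $P_i$.

Build the tree by splitting $P_{i+1}$ into $P_{i-1}$ and $u_iP_i$, and splitting $uP_i$, for $u\ge2$, into $\lfloor u/2\rfloor P_i$ and $\lceil u/2\rceil P_i$. The distinct integers obtained from $u$ by repeated halving sum to $O(u)$. The multiples of $P_i$ therefore contribute $O(|P_{i+1}|+g_{i-1})$, with $O(|P|)$ for the first and last indices. Both sequences change by a factor of at least 2 every two steps, so the total is $O(|P|)$. ∎

Call a set of slots *separated* if its members have pairwise cyclic distance at least 3. Put $r_0=\max(3,\lfloor c/100\rfloor)$. If $c=2$, we allow transfers of size 3 formally; they are replaced in Section 6.2.

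**Lemma 5.** *The effect of a sparse flow is realized by a plan with sizes at most $r_0$, with $S=O(ka)$ and $\lambda=O(k)$. Slots of equal degree are sources equally often. If $a\ge100$ and every edge of positive weight has separated endpoints, all transfers of size at least 3 can be taken separated.*

*Proof.* All weights are $O(kc)$, and $r_0-2\ge c/400$. So there is one integer $\nu=O(k)$ such that every weight can be written
$$\tau=r_1+\dots+r_\nu-2\nu,\qquad2\le r_i\le r_0.$$
Partition the edges into $O(1)$ matchings in which endpoints of different edges have distance at least 3. Split each matching into classes according to weight.

Let $G$ be a class of weight $\tau$. For each $i$, divide $G$ into as few groups of at most $\lfloor r_i/2\rfloor$ edges as possible. Each group gives a transfer of size $r_i$, with the tails as sources, the heads as targets, and idle slots added as needed. Also add $\nu$ transfers of size 2 backwards along each edge.

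This moves exactly $\tau$ units along each edge of $G$, with total size at most $7\nu|G|+\tau$. Summing over the classes gives $S=O(ka)$. A slot of degree $d$ is a source exactly $\nu d$ times.

It remains to choose the idle slots. If $a<100$, then $S=O(k)$ and any choice works. Otherwise choose them one at a time among the $\lfloor a/2\rfloor$ slots that have been idle least often. Avoid the fewer than $5r_0$ slots within distance 2 of the current members. No slot is then idle more than $2S/a+1$ times.

Thus $\lambda=O(k)$. Every slot has enough points because $\theta/k\to\infty$. ∎

## 6. Proof of Theorem B

### 6.1. The case $k\ge4$, $c\ge3$

We apply Proposition 3 to the plan given by Lemmas 4 and 5.

**Condition (P).** By (7), $E+c=o(R)$. Also $(r_0-1)n'\le2ka+kbc/100$. Since $k^2\le2^k\le8N_{k-3}$, we have $kbc\le8M/k\le16R$. So (P) holds.

**Condition (H).** For $i\le k-2$ we have $m\ge n_i+2a_{i+1}-1$. Hence $q_{i+1}\le\lceil N_i/2\rceil$. Also $n_i\le\lfloor N_i/2\rfloor$ for $i\ge2$. This settles the case $q_i=1$.

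Now let $N_i>m$. By (4) it suffices that $\psi N_i\ge n_i$, where
$$\psi=1-\frac{n_i+a_{i+1}}m\ge\frac{a_{i+1}-1}{n_i+2a_{i+1}-1}\ge\frac1{i+3}.$$
This is clear if $N_{i-1}\ge i(i+3)$. Otherwise $i$ and $N_{i-1}$ are bounded, so $a_i\to\infty$, $n_i=a_i+O(1)$ and $\psi\ge1/3-o(1)$. Moreover $N_{i-1}\ge4$, since $i=2$ and $a_1\le3$ would give $N_2\le m$. Thus $\psi N_i\ge(4/3-o(1))a_i\ge n_i$.

**Condition (Q).** For $k=4$ it holds because $b\to\infty$, $1\le j\le b/3+1$ and $\lambda=O(1)$. For $k\ge5$ it suffices that
$$\psi'M'\ge n'+n_{k-3}+1+2\lambda,\qquad\text{where }\ \psi'=1-\frac{n'+1}m\ge\frac{2b-2}{n'+2b-1}\ge\frac2{k+1}.$$
If $N_{k-3}\ge2k(k+1)$, then $M'/(k+1)$ is at least $2kb\ge n'+n_{k-3}+1$, and it is also at least $2\lambda$. Otherwise $k$ and $N_{k-3}\ge4$ are bounded and $b\to\infty$. The left side is then at least $(8/3-o(1))b$, and the right side is $b+O(1)$.

### 6.2. The case $c=2$

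Here $Y=(\mathbb P^1)^n$ with $n=k-1\to\infty$. We need one more kind of transfer. It uses a set $I$ of three slots, a box $Q_I=z\otimes(\mathbb C^2)^{\otimes3}$ with $z\in X_{k-4}$ general, and the four points at the vertices $000,011,101,110$ of the box.

Each of the other four vertices is adjacent to three of these. So for general $v_i\in A_I$ the span of the four tangent spaces contains $A_I\otimes Q_I$, and Lemma 1 remains valid. A slot of $I$ supplying $u$ of the points receives $8+u(n-3)$ dimensions instead of $4+un$. Its load changes by $4-3u$.

Take the plan of Lemmas 4 and 5. Replace each formal transfer of size 3 by one new transfer and two transfers of size 2, using
$$(-3,3,0)=(1,1,-2)+(-2,0,2)+(-2,2,0).$$
We still have $S=O(ka)$ and $\lambda=O(k)$.

To prove (3), specialize the last three coordinates of all points to basis vectors, keeping each box a coordinate box of full dimension. Spread the ordinary own points evenly over the eight resulting copies of $V_{k-4}$. An ordinary own point gives a tangent space in one copy and a point in three others. A transfer gives at most one point or tangent space in each copy. The dimensions add up to $L_\alpha-f_\alpha$.

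Each copy thus contains general tangent spaces and general points of $(\mathbb P^1)^{k-4}$, of total dimension at most
$$q(n+1)/8+O(k^2+ka).$$
By (7) and $M=2^{k-1}$, this is at most $M/8$. They are independent by [CGG] and (F2).

### 6.3. The case $k=3$

Here $a,b,c,\theta\to\infty$ and $\theta\le b/2$. By (F3) the tangent spaces within a slot are dependent. We recover the lost dimensions by a further collision. Order the slots so that the heavy ones are consecutive.

**The collision.** Suppose that a plan has $\lambda=O(1)$ and that every slot is a source the same number $p$ of times. Divide each slot into halves of sizes $\lfloor s_\alpha/2\rfloor$ and $\lceil s_\alpha/2\rceil$, with all points used by transfers in the first half. For $i$ in slot $\alpha$ put
$$v_i(t)=e_\alpha+t\varepsilon_ie_{\alpha+1}+t^2\mu_ie_{\alpha-1}.$$
Here $\varepsilon_i\in\{0,1\}$ records the half. The $\mu_i$ are distinct, except that the two points of a source pair have the same value.

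Let $A_I(t)$ be spanned by the $v_i(t)$ of the transfer and the $e_\alpha$ of its targets. Apply Lemma 1 and let $t\to0$. The limit contains $\bigoplus e_\alpha\otimes U_\alpha$.

By (F4), each ordered pair $i\ne l$ in slot $\alpha$, other than a source pair, also gives a vector $\beta_i\otimes\gamma_l$. It goes to slot $\alpha+1$ if the halves differ, and to slot $\alpha-1$ otherwise. Let $U_\alpha^+$ be the span of $U_\alpha$ and the vectors received. Then $d_s\ge\sum\dim U_\alpha^+$.

Slot $\alpha$ sends $s_\alpha(s_\alpha-1)-2p$ vectors, of which $2\lfloor s_\alpha/2\rfloor\lceil s_\alpha/2\rceil$ go to $\alpha+1$. Let $\delta_\alpha$ be the number received minus the number sent. The $\delta_\alpha$ do not depend on $p$ and sum to zero. They are $O(n)$, and they vanish except at the at most four slots next to a change in $s_\alpha$.

**The plan.** Start from the flow of Lemma 4 and modify it in three steps.

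1. Add at most three edges to cancel the $\delta_\alpha$.
2. Reroute each edge $\alpha\to\alpha'$ with non-separated endpoints through $\alpha+6$.
3. If the maximum degree is now $\Delta$, add edges of weight zero to make all degrees $2\Delta$. This is possible because the missing degrees have even sum and none exceeds the sum of the others.

The flow is still sparse. Lemma 5 gives a plan of the kind assumed above, for which the numbers $L_\alpha+\delta_\alpha$ are all at most $M$ or all at least $M$. It remains to prove
$$\dim U_\alpha^+\ge\min(L_\alpha+\delta_\alpha,M).\tag{8}$$

**Counting generators.** The tangent spaces at the own points span $s_\alpha(n+1)-s_\alpha(s_\alpha-1)$ dimensions. Pass to the quotient, a space of $(b-s_\alpha)\times(c-s_\alpha)$ matrices. There a transfer of size $r$ contributes $0$, $r-1$, $2r$ or $r$ generators, according as $\alpha$ is a source, idle, a target or not a member. Adding the received vectors and the ordinary points, the total count is $L_\alpha+\delta_\alpha$.

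By (F2) we may omit the ordinary points outside slots $\alpha-1,\alpha,\alpha+1$. We show that the remaining generators are independent.

**Independence.** Specialize the images of the $\gamma_l$ to coordinate columns. Each column has dimension at least $b-q\ge b/3$.

No transfer has points in two of the slots $\alpha-1,\alpha,\alpha+1$. Indeed, transfers of size 2 have both points in one slot, and larger transfers are separated. Hence the $\beta_i$ of these three slots are jointly general.

Put the points of each neighbouring slot in distinct columns. The column of such a point $l$ receives $\beta_l$ and at most one half of the $\beta_i$ of that slot, rounded up. It may also receive the vector of the partner of $l$, from a transfer of size 2 with target $\alpha$. These are at most $q/2+3$ general vectors.

- If $\theta\le0.4b$, use the same $q$ columns for both neighbours. This fits because $q+6\le b-q$.
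- If $\theta>0.4b$, use disjoint columns. This fits because $q/2+3\le b-q$. In this case $c>0.4m$, so $b\le m-2c+2<0.2m+2$, and $q\le c/4$.

In either case at least $c/6$ columns of the quotient are still unused. Place the remaining points of each transfer in distinct columns among these. A transfer needs at most $c/100$ columns and adds at most two general vectors to each. The number of these columns with room less than 2 never exceeds
$$\frac{2S}{b/3-2}=O(a/b)=O(c/K).$$
So all transfers can be placed, and the vectors in every column are independent. This proves (8), and Theorem B. ∎
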